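\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Convex variants of Lusin's conjecture]{On smooth convex variants of Lusin's conjecture and of Stein's weighted $L^2$ conjecture for maximal partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Carleson's theorem can fail for the dilates of a single convex body. In every dimension $n\geq 3$ there are a symmetric, strictly convex body $K$ with $C^\infty$ boundary and a continuous function whose Fourier partial sums over $rK$ diverge almost everywhere. The same happens for the circular double cone, for arbitrarily small $C^{1,\alpha}$ perturbations of the ball, and for a generic convex body. For all these bodies the maximal partial sum operator satisfies no weighted $L^2$ inequality of Stein's type, whichever maximal function is applied to the weight.
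\end{abstract}
\maketitle

\section{Introduction}

In this paper a \emph{convex body} is a compact convex set $K\subset\R^n$ with the origin in its interior. Its gauge is denoted by $\rho$, so that $rK=\{\rho\le r\}$. With $e(t)=e^{2\pi i t}$, $f\in L^2(\R^n)$ and $F\in L^2(\T^n)$, put
\[
S_{rK}f(x)=\int_{rK}\hat f(\xi)e(\xi\cdot x)\,d\xi,\qquad
S_{rK}F(x)=\sum_{\xi\in rK\cap\Z^n}\hat F(\xi)e(\xi\cdot x),\qquad
S_K^*f=\sup_{r>0}|S_{rK}f|.
\]

Fefferman \cite{F3} proved that for $n\ge2$ the ball multiplier is bounded on $L^p$ only when $p=2$. Two questions about $L^2$ remained. One was posed by Stein \cite{St}. When $K$ is the ball, is
\begin{equation}\label{stein}
\int |S_Kf|^2w\lesssim\int|f|^2\,\mathcal Mw,
\end{equation}
where $\mathcal Mw(x)$ is the largest average of $w$ over a line segment centered at $x$? Zhang \cite{Z} showed that \eqref{stein} fails by a power for suitable convex bodies with $C^k$ boundary. He also showed that it holds for polytopes if $\mathcal Mw$ is replaced by $(\mathcal Mw^s)^{1/s}$ with $s>1$. He suggested that an inequality valid for all convex bodies may need a larger maximal function, built on generalized arithmetic progressions.

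The other question is older, and concerns the maximal operator $S_K^*$ with the weight $w=1$.

\begin{conjecture}[Lusin's conjecture for the dilates of $K$]\label{lusin}
For every $f$ in $L^2(\R^n)$ or $L^2(\T^n)$, we have $S_{rK}f\to f$ almost everywhere as $r\to\infty$.
\end{conjecture}

For $n=1$ this is Carleson's theorem \cite{C}. It is true for polytopes \cite{F1}, and for the ball it is a well-known open problem. We know of no convex body for which it had been shown to fail. We will see that it does fail, even for smooth strictly convex bodies and continuous functions.

Say that $K$ has the \emph{divergence property} if there are a continuous function $F$ on $\T^n$ and a continuous, rapidly decreasing function $f$ on $\R^n$ such that
\[
\limsup_{r\to\infty}|S_{rK}F(x)|=\limsup_{r\to\infty}|S_{rK}f(x)|=\infty\qquad\text{for almost every }x.
\]

\begin{theorem}\label{main}
For every $n\ge3$ there is an origin-symmetric, strictly convex body $K\subset\R^n$ with $C^\infty$ boundary that has the divergence property. Its Gaussian curvature is positive except at two points.
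\end{theorem}

The body is given by an explicit formula. The phenomenon is also far from exceptional. Write $\xi=(\xi',\xi_n)$ with $\xi'\in\R^{n-1}$.

\begin{theorem}\label{more}
Let $n\ge3$. The following convex bodies have the divergence property.
\begin{enumerate}
\item[(a)] Every body whose tangent cone at some boundary point is not polyhedral. An example is the double cone $\{|\xi'|+|\xi_n|\le1\}$.
\item[(b)] The perturbed ball
\[
K_\omega=\{\xi:\ |\xi|^2+\omega(|\xi'|-\xi_1)\le1\},
\]
for every convex $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(s)/s^2\to\infty$ as $s\to0$.
\item[(c)] Every body in a dense $G_\delta$ subset of the space of convex bodies with the Hausdorff metric.
\end{enumerate}
\end{theorem}

The bodies in (b) are uniformly convex. If $\omega(s)=\eta s^{1+\alpha}$ with $0<\alpha<1$, then $\partial K_\omega$ tends to the unit sphere in $C^{1,\alpha}$ as $\eta\to0$. We may also let $\omega(s)/s^2$ grow as slowly as we wish. So Conjecture \ref{lusin} can fail as soon as either the lower or the upper bound on the curvature is given up.

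For maximal partial sums, it follows that no enlargement of $\mathcal M$ can repair \eqref{stein}.

\begin{corollary}\label{weights}
Let $K$ be any of the bodies in Theorems \ref{main} and \ref{more}, and let $w,W:\R^n\to[0,\infty]$ be measurable. If
\begin{equation}\label{twoweight}
\int(S_K^*f)^2\,w\le\int|f|^2\,W\qquad\text{for all }f\in L^2(\R^n),
\end{equation}
then $W=\infty$ almost everywhere on $\{w>0\}$.
\end{corollary}

Our method does not reach the ball itself, other bodies with $C^2$ boundary of everywhere positive curvature, or dimension $2$. Nor does it decide whether the single operator $S_K$ is controlled by $(\mathcal Mw^s)^{1/s}$ for large $s$.

\subsection{Ideas behind the counterexample}
A line meets the dilates of $K$ in intervals. Hence Carleson's theorem applies to every function whose spectrum lies on a line. Our main observation is that convexity gives no such protection on a plane. On a suitable plane, the dilates of one convex body can cut out a family of shells, each of which contains arbitrarily large discs.

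Given such shells, we place the pieces of a martingale in them in an order unrelated to the order of the martingale. This part of the argument is not new in spirit. The bad order is the one used by Olevski\u{\i} and Ul'yanov to rearrange the Haar system (see \cite{O}). Karagulyan \cite{K} placed such pieces in angular sectors to prove that maximal directional Hilbert transforms are unbounded, and sectors bounded by parabolas were used in the same way in \cite{GRSY}. Restricting a multiplier to a plane goes back to de Leeuw \cite{dL}. We give complete proofs.

\subsection{Historical background}
The earlier divergence results for $L^2$ functions that we know of let the convex summation region change its shape. Fefferman \cite{F2} used rectangles with independent side lengths. Karagulyan and Muradyan \cite{KM} used triangles and eccentric discs, and theirs is the work closest to ours. For the dilates of a fixed body, convergence holds in the case of cubes \cite{Sj} and polytopes \cite{F1}. It also holds for general bodies when $f$ has a logarithm of regularity \cite{CS,CMP}.

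On the weighted side, Carbery \cite{Ca} proved inequalities of the form \eqref{twoweight} for the maximal Bochner--Riesz means of positive order in the plane. The counterexamples to \eqref{stein} in \cite{Z} come from counterexamples to the Mizohata--Takeuchi conjecture \cite{Cai,CZ}. A power loss in that conjecture is now known for the sphere as well \cite{CFKOZZ}. The present examples use a different mechanism.

For comparison with Corollary \ref{weights}, here is Fefferman's argument for polytopes, carried out with weights.

\begin{theorem}\label{poly}
Let $K\subset\R^n$ be a convex polytope with the origin in its interior, and let $s>1$. For every bounded continuous $w\geq0$,
\[
\int(S_K^*f)^2\,w\lesssim_{K,s}\int|f|^2\,(\mathcal M^{n+1}w^s)^{1/s},
\]
where $\mathcal M^{n+1}$ is the $(n+1)$-fold iterate of $\mathcal M$.
\end{theorem}

\begin{proof}
Let $H_\nu^r$ be the operator with multiplier $1_{\{\nu\cdot\xi\le r\}}$. Then $\sup_r|H^r_\nu g|$ is the Carleson operator acting on lines parallel to $\nu$. That operator is bounded on $L^2(v)$ for $v\in A_2(\R)$ \cite{HY}, and $(Mw^s)^{1/s}$ is an $A_1$ weight with constant $O_s(1)$ \cite{CR}, where $M$ is the Hardy--Littlewood operator. Hence
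\[
\int\sup_r|H_\nu^rg|^2\,w\lesssim_s\int|g|^2(\mathcal Mw^s)^{1/s}.
\]
Cut $\R^n$ into finitely many simplicial cones, on each of which $\rho$ is a linear form $\nu\cdot\xi$. On such a cone $S_{rK}$ is a product $H_\nu^rH_{\nu_1}^0\cdots H_{\nu_n}^0$. Apply the last inequality $n+1$ times.
\end{proof}

Taking $w=1$ gives Conjecture \ref{lusin} for polytopes on $\R^n$, and the periodic case follows by transference \cite{KT}.

\subsection{Organization of the paper}
Section \ref{outline} constructs the basic trigonometric polynomial and outlines the argument. Section \ref{proof} proves Theorems \ref{main} and \ref{more}. Section \ref{variants} proves Corollary \ref{weights} and a quantitative form of the counterexample.

\section{Outline of the proof of Theorem \ref{main}}\label{outline}

Call a function $q:\R^2\to\R$ \emph{wide} if the following holds. For all $t\in[1,2]$ and $R>1$, there is a disc of radius $R$, at distance at least $R$ from the origin, on which $|q-t|<1/R$. The model example is
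\[
q_0(\zeta)=|\zeta|-\zeta_1,
\]
whose level sets are confocal parabolas. Since $q_0(\zeta)=\zeta_2^2/(|\zeta|+\zeta_1)$, we have $q_0\to t$ uniformly on the disc of radius $R$ about $(H^2,H\sqrt{2t})$ as $H\to\infty$. So $q_0$ is wide.

\subsection{A construction of Olevski\u{\i}--Karagulyan type}
We write $\spec P$ for the set of frequencies of a trigonometric polynomial $P$. The letter $C$ denotes absolute constants.

\begin{lemma}\label{tree}
Let $q$ be wide, let $m\ge2$ be an integer, and let $0<\eps\le1/2$. There is a trigonometric polynomial $P$ on $\T^2$ with $\|P\|_\infty\le1$ and $\spec P\subset\{1<q<2\}$ such that
\begin{equation}\label{big}
\max_{1\le t\le2}\Big|\sum_{q(\zeta)<t}\hat P(\zeta)e(\zeta\cdot y)\Big|\ge\frac{\eps m}{16}
\end{equation}
for all $y$ outside a set of measure at most $C(m\eps^2+m^{-1})$. If $q=q_0$, we may also require $|\zeta|\le2^{Cm^2}$ on $\spec P$.
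\end{lemma}

\begin{proof}
\emph{Step 1: a switch.} Let $L=m^3$. The indicator of $\{\theta\in\T:\cos2\pi\theta>0\}$ has real Fourier coefficients $b_l$ with $b_0=1/2$, $b_{\pm1}=1/\pi$ and $|b_l|\le1/(\pi|l|)$. Let $p$ be its Fej\'er mean, so that $\hat p(l)=(1-\frac{|l|}{L+1})_+\,b_l$. Then $0\le p\le1$ and
\[
c:=\int_\T p(\theta)\cos2\pi\theta\,d\theta=\frac{L}{(L+1)\pi}\in\Big[\frac14,1\Big].
\]
Since $\int p=b_0=\sum_l b_l^2$, we also have
\[
\eta:=2\int_\T p(1-p)=2\sum_l\big(b_l^2-\hat p(l)^2\big)\le\frac{C\log L}{L}\le\frac{C}{m^2}.
\]

\emph{Step 2: the recursion.} Let $\mathcal D_k$ be the set of dyadic subintervals of $[1,2]$ of length $2^{-k}$. For such an interval $I$, let $t_I$ be its midpoint and let $I_-,I_+$ be its left and right halves.

For $0\le k\le m$ we construct trigonometric polynomials $P_k$ and $w_I$ $(I\in\mathcal D_k)$, and a compact, convex, origin-symmetric set $\Omega_k\subset\R^2$ containing their spectra. They will satisfy
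\begin{equation}\label{inv}
|P_k|\le1,\qquad w_I\ge0,\qquad\sum_{I\in\mathcal D_k}w_I=1.
\end{equation}
Start with $P_0=0$, $w_{[1,2]}=1$ and $\Omega_0=[-1,1]^2$.

Suppose generation $k<m$ is defined. Because $q$ is wide, for each $I\in\mathcal D_k$ we can choose $\xi_I\in\Z^2$ with
\begin{equation}\label{choice}
\xi_I\notin8\Omega_k,\qquad|q-t_I|<2^{-m-1}\ \text{ on }\ \xi_I+3\Omega_k.
\end{equation}
Write $\theta_I=\xi_I\cdot y$ and set
\begin{gather*}
a_I=w_I(1-|P_k|^2),\qquad f_I=\eps\,a_I\,e(\theta_I),\qquad P_{k+1}=P_k+\sum_{I\in\mathcal D_k}f_I,\\
w_{I_+}=w_I\,p(\theta_I),\qquad w_{I_-}=w_I\,(1-p(\theta_I)).
\end{gather*}
Let $\Omega_{k+1}$ be a compact, convex, origin-symmetric set containing $3\Omega_k+l\xi_I$ for all $I\in\mathcal D_k$ and all integers $|l|\le L$. It contains the spectra of the new polynomials. Moreover
\[
|P_{k+1}|\le|P_k|+\tfrac12(1-|P_k|^2)\le1,
\]
so \eqref{inv} persists.

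Put $P=P_m$. We have $\spec f_I\subset\xi_I+3\Omega_k$ and $1+2^{-m}\le t_I\le2-2^{-m}$. Thus \eqref{choice} gives $\spec P\subset\{1<q<2\}$.

\emph{Step 3: two mean values.} By convexity and symmetry, \eqref{choice} implies
\begin{equation}\label{far}
(l\xi_I+4\Omega_k)\cap4\Omega_k=\emptyset\qquad(I\in\mathcal D_k,\ l\in\Z\setminus\{0\}).
\end{equation}
So $P_{k+1}-P_k$ is orthogonal to $P_k$. It is also bounded by $\eps$, and therefore
\begin{equation}\label{Pk}
\int_{\T^2}|P_k|^2\le k\eps^2.
\end{equation}
Next let $V_k=\sum_{I\in\mathcal D_k}w_I^2$, which takes values in $[0,1]$. Then
\[
V_k-V_{k+1}=\sum_{I\in\mathcal D_k}2w_I^2\,p(\theta_I)(1-p(\theta_I)).
\]
By \eqref{far}, the integral of the right side is $\eta\int V_k\le\eta$. As $V_0=1$, we get
\begin{equation}\label{Vk}
\int_{\T^2}(1-V_k)\le k\eta.
\end{equation}

\emph{Step 4: the maximal function.} Let $J\in\mathcal D_m$, and let $I$ belong to a generation $k<m$. Then $|t_I-t_J|\ge2^{-m-1}$. By \eqref{choice},
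\[
\sum_{q(\zeta)<t_J}\hat P(\zeta)e(\zeta\cdot y)=\sum_{I:\ t_I<t_J}f_I(y),
\]
where $I$ runs over all generations $k<m$. Average the real parts over $J$ with the weights $w_J(y)$. This shows that the left side of \eqref{big} is at least $\sum_{k<m}Y_k$, where
\[
Y_k=\sum_{I\in\mathcal D_k}(\operatorname{Re}f_I)\sum_{J\in\mathcal D_m:\ t_J>t_I}w_J.
\]
The intervals $J$ with $t_J>t_I$ fill $I_+$ and the intervals of $\mathcal D_k$ to the right of $I$. Let $U_I$ be the sum of $w_{I'}$ over those $I'\in\mathcal D_k$ that lie to the right of $I$. Then
\[
Y_k=\eps\sum_{I\in\mathcal D_k}a_I\cos(2\pi\theta_I)\,\big(w_I\,p(\theta_I)+U_I\big),\qquad|Y_k|\le\eps.
\]
Split $Y_k=Z_k+D_k$, where
\[
Z_k=\eps c\sum_{I\in\mathcal D_k}a_Iw_I=\eps c\,(1-|P_k|^2)V_k.
\]

The remainder $D_k$ is a sum of terms $g\,e(l\theta_I)$ with $l\neq0$ and $\spec g\subset4\Omega_k$. By \eqref{far} its spectrum misses $4\Omega_k$. On the other hand, $Y_k$ and $Z_k$ have spectra in $2\Omega_{k+1}$. Since the sets $\Omega_k$ increase, the $D_k$ are mutually orthogonal. As $|D_k|\le2\eps$, we get $\|\sum_kD_k\|_2\le2\eps\sqrt m$. By Chebyshev's inequality,
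\[
\Big|\sum_{k<m}D_k\Big|\le\frac{\eps m}{16}\qquad\text{outside a set of measure }C/m.
\]

For the main term, $Z_k\ge\frac\eps4\big(1-|P_k|^2-(1-V_k)\big)$. By \eqref{Pk}, \eqref{Vk} and Markov's inequality,
\[
\sum_{k<m}\big(|P_k|^2+1-V_k\big)\le\frac m2\qquad\text{outside a set of measure }2m\eps^2+2m\eta.
\]
Away from the two exceptional sets, $\sum_kY_k\ge\eps m/8-\eps m/16$. This proves \eqref{big}.

\emph{Step 5: the size of the spectrum when $q=q_0$.} Use the boxes $\Omega_k=[-T_k^2,T_k^2]\times[-T_k,T_k]$, with $T_0=1$. At generation $k$ take
\[
H=C_02^mT_k,\qquad\xi_I=\big(H^2,\lfloor H\sqrt{2t_I}\rfloor\big),\qquad T_{k+1}=3LH,
\]
where $C_0$ is a large integer. On $\xi_I+3\Omega_k$ we have $\zeta_2=H\sqrt{2t_I}\,(1+O(T_k/H))$ and $|\zeta|+\zeta_1=2H^2(1+O(T_k/H))$. Hence $q_0=t_I+O(T_k/H)$ there, and \eqref{choice} holds. Finally, $T_m=(3C_02^mm^3)^m\le2^{Cm^2}$.
\end{proof}

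\subsection{A detailed outline of the proof of Theorem \ref{main}}
Consider first the double cone in $\R^3$, whose gauge is $\rho(\xi)=|\xi'|+|\xi_3|$. On a plane parallel to one of its tangent planes we have
\begin{equation}\label{cone}
\rho(\zeta_1,\zeta_2,N-\zeta_1)=N+q_0(\zeta)\qquad\text{whenever }\zeta_1\le N.
\end{equation}
Let $P$ be as in Lemma \ref{tree} with $q=q_0$, and let $N$ be a large integer. Up to a unimodular factor and a change of variables, the partial sums of
\[
e(Nx_3)\,P(x_1-x_3,x_2)
\]
over the dilates of the cone are the sums in \eqref{big}. This polynomial is bounded by $1$. When $\eps=m^{-2/3}$, its maximal partial sum is at least $m^{1/3}/16$ on most of the torus. Adding many such polynomials at widely separated frequencies gives divergence.

The apex of the cone is not essential, because partial sums depend only on the \emph{order} in which $\rho$ lists the frequencies. If $\omega$ is increasing, then $\omega(q_0)$ gives the same order as $q_0$. A convex $\omega$ that vanishes to infinite order at $0$ makes $\omega(q_0)$ convex and $C^\infty$. Adding a strictly convex function that is flatter still does not change the order at small scales. This produces the boundary of the body in Theorem \ref{main} near its poles.

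\section{Proof of Theorems \ref{main} and \ref{more}}\label{proof}

\subsection{From wide functions to divergence}
Say that $K$ \emph{imitates} $q:\R^2\to\R$ if for every finite set $\Lambda\subset\{q>0\}$ there is an affine map $A:\R^2\to\R^n$ such that
\begin{equation}\label{order}
q(\zeta)<q(\zeta')\ \Longrightarrow\ \rho(A\zeta)<\rho(A\zeta')\qquad(\zeta,\zeta'\in\Lambda).
\end{equation}
For $j\ge1$, a \emph{$j$-block} for $K$ is a trigonometric polynomial $Q$ on $\T^n$, together with a finite set $\mathcal R\subset(0,\infty)$, such that
\begin{enumerate}
\item[(i)] $\|Q\|_\infty\le1$ and $0\notin\spec Q$;
\item[(ii)] $\mathcal R$ is disjoint from $\rho(\spec Q)$;
\item[(iii)] $\max_{r\in\mathcal R}|S_{rK}Q|\ge4^j$ outside a set of measure at most $2^{-j}$.
\end{enumerate}

\begin{lemma}\label{blocks}
If $K$ imitates a wide function, then $K$ has a $j$-block for every $j$.
\end{lemma}

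\begin{proof}
Apply Lemma \ref{tree} with $\eps=m^{-2/3}$ and $m$ large. The right side of \eqref{big} is then at least $4^j$, and the exceptional set has measure at most $2^{-j}$. Let $\Lambda=\spec P$ and choose $A$ satisfying \eqref{order}.

Condition \eqref{order} consists of finitely many strict inequalities. After a small perturbation we may therefore assume that $A$ is injective, has rational coefficients, and does not vanish on $\Lambda$. Since $\rho$ is homogeneous, we may also clear denominators. So $A\zeta=b+B\zeta$, where $b\in\Z^n$ and $B$ is an integer matrix of rank $2$. Put
\[
Q(x)=\sum_{\zeta\in\Lambda}\hat P(\zeta)e(A\zeta\cdot x)=e(b\cdot x)\,P(B^{\mathsf T}x).
\]
Then (i) holds. By \eqref{order}, each of the finitely many sets $\Lambda\cap\{q<t\}$ equals $\Lambda\cap\{\rho\circ A\le r\}$ for some $r>0$ outside $\rho(A\Lambda)$. Let $\mathcal R$ consist of one such $r$ for each set. The map $x\mapsto B^{\mathsf T}x$ from $\T^n$ to $\T^2$ preserves Haar measure, so (iii) follows from \eqref{big}.
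\end{proof}

\begin{lemma}\label{hump}
If $K$ has a $j$-block for every $j$, then $K$ has the divergence property.
\end{lemma}

\begin{proof}
Let $(Q_j,\mathcal R_j)$ be the blocks, and let $X_j=\mathcal R_j\cup\rho(\spec Q_j)$. This is a finite set of positive numbers. Choose positive integers $N_j$ inductively, so large that distinct elements of $N_jX_j$ differ by more than $1$ and
\[
\min N_{j+1}X_{j+1}>1+\max N_jX_j.
\]
The function $F(x)=\sum_{j\ge1}2^{-j}Q_j(N_jx)$ is continuous. For $r\in\mathcal R_j$,
\[
S_{N_jrK}F(x)=\sum_{i<j}2^{-i}Q_i(N_ix)+2^{-j}(S_{rK}Q_j)(N_jx).
\]
Hence $\max_{r\in N_j\mathcal R_j}|S_{rK}F|\ge2^j-1$ outside a set of measure at most $2^{-j}$. The Borel--Cantelli lemma gives the assertion on $\T^n$.

For $\R^n$, take a Schwartz function $\chi$ that is positive everywhere and has $\operatorname{supp}\hat\chi\subset K\cap(-K)$. For example, $\chi=|\psi|^2*|\psi|^2$ works if $\psi$ is a nonzero Schwartz function with small Fourier support, because such a $\psi$ is real-analytic. Let $f=\chi F$.

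If $r\in N_j\mathcal R_j$ and $\xi$ is a frequency of $F$, then $|\rho(\xi)-r|>1$. So $\xi+\operatorname{supp}\hat\chi$ lies inside $rK$ when $\xi\in rK$, and is disjoint from $rK$ otherwise. Consequently $S_{rK}f=\chi\,S_{rK}F$ for all these $r$, which gives the assertion on $\R^n$.
\end{proof}

\subsection{The smooth body and the perturbed balls}
From now on we also write $q_0(z)=|z|-z_1$ for $z\in\R^{n-1}$. This function is convex, nonnegative and homogeneous of degree one. Since $n\ge3$, we may regard $\R^2$ as the first coordinate plane in $\R^{n-1}$. Let $e_n=(0,\dots,0,1)$.

\begin{lemma}\label{pole}
Suppose that near $e_n$ the body $K$ coincides with $\{\xi_n\le1-\Psi(\xi')\}$, where $\Psi$ is continuous and $\Psi(0)=0$. Let $\omega$ be convex on $[0,\infty)$, with $\omega(0)=0$ and $\omega(s)>0$ for $s>0$. Assume that
\begin{equation}\label{asymp}
\frac{\Psi(\delta z)}{\omega(\delta q_0(z))}\longrightarrow1\qquad\text{as }\delta\downarrow0,
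\end{equation}
locally uniformly on $\{q_0>0\}$. Then $K$ imitates $q_0$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\R^2\cap\{q_0>0\}$ be finite. Put $A_\delta\zeta=(\delta\zeta,1)\in\R^{n-1}\times\R$ and $r_\zeta=\rho(A_\delta\zeta)$. As $\delta\to0$ we have $r_\zeta\to1$, and $A_\delta\zeta/r_\zeta$ is a boundary point near $e_n$. Hence
\[
1-\frac1{r_\zeta}=\Psi\Big(\frac{\delta\zeta}{r_\zeta}\Big)=(1+o(1))\,\omega\Big(\frac{\delta q_0(\zeta)}{r_\zeta}\Big).
\]
Convexity gives $\omega(\lambda s)\ge\lambda\omega(s)$ for $\lambda\ge1$. So if $q_0(\zeta)<q_0(\zeta')$, then
\[
\liminf_{\delta\to0}\frac{1-1/r_{\zeta'}}{1-1/r_\zeta}\ge\frac{q_0(\zeta')}{q_0(\zeta)}>1.
\]
The numerator and denominator are positive for small $\delta$, so $r_\zeta<r_{\zeta'}$. As $\Lambda$ is finite, \eqref{order} holds with $A=A_\delta$ once $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
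Let $E(s)=se^{-1/s}$ for $s>0$ and $E(s)=0$ for $s\le0$. Then $E$ is smooth, $E'>0$ on $(0,\infty)$, and $E''(s)=s^{-3}e^{-1/s}>0$ there. Define
\[
\Psi(z)=E(q_0(z))+E(|z|^2),\qquad z\in\R^{n-1}.
\]
This function is convex, tends to infinity with $|z|$, and has a positive definite Hessian for $z\ne0$.

It is also $C^\infty$. Indeed, $q_0$ is smooth away from $0$, its derivatives grow at most like a negative power of $|z|$ near $0$, and $0\le q_0(z)\le2|z|$. Since $E$ vanishes to infinite order at $0$, every derivative of $E(q_0(z))$ is $O(|z|^N)$ near $0$, for all $N$.

Choose a smooth, even, convex function $\mu$ on $\R$ with $\mu(s)=|s|$ for $|s|\ge\frac12$ and $\mu''>0$ on $(-\frac12,\frac12)$. Set
\[
G(\xi)=\xi_n+\Psi(\xi'),\qquad d(\xi)=\frac{G(\xi)-G(-\xi)}2,\qquad\Phi(\xi)=\frac{G(\xi)+G(-\xi)}2+\mu(d(\xi)),
\]
and let
\[
K=\{\xi\in\R^n:\Phi(\xi)\le1\}.
\]
The function $(a,b)\mapsto\frac{a+b}2+\mu(\frac{a-b}2)$ is convex, is nondecreasing in each variable, and is at least $\max(a,b)$. So $\Phi$ is smooth, even and convex, and $K$ is compact. Since $\Phi(0)=\mu(0)<1$, the set $K$ is a symmetric convex body and $\nabla\Phi\ne0$ on $\partial K$. Thus $\partial K$ is $C^\infty$.

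We check the curvature. The only boundary points with $\xi'=0$ are $\pm e_n$. Let $\xi$ be any other boundary point, and let $u=(u',u_n)\neq0$ be tangent there. With $\lambda=\frac12(1+\mu'(d))\in[0,1]$,
\[
\nabla^2\Phi(\xi)(u,u)=\lambda\,\nabla^2\Psi(\xi')(u',u')+(1-\lambda)\,\nabla^2\Psi(-\xi')(u',u')+\mu''(d)\,(\partial_ud)^2.
\]
This is positive if $u'\ne0$. If $u'=0$, tangency gives $0=\partial_u\Phi=\mu'(d)u_n$. Then $d=0$, and the last term is $\mu''(0)u_n^2>0$. So the curvature is positive except at $\pm e_n$, and in particular $K$ is strictly convex.

Near $e_n$ we have $d>\frac12$, so $\Phi=G$ and $K$ coincides with $\{\xi_n\le1-\Psi(\xi')\}$. Also
\[
\frac{E(\delta^2|z|^2)}{E(\delta q_0(z))}\longrightarrow0\qquad\text{as }\delta\downarrow0,
\]
locally uniformly on $\{q_0>0\}$. So \eqref{asymp} holds with $\omega=E$. Lemmas \ref{pole}, \ref{blocks} and \ref{hump} finish the proof.
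\end{proof}

\begin{proof}[Proof of Theorem \ref{more}(b)]
The function $\omega$ is increasing, and positive on $(0,\infty)$. Hence $\omega\circ q_0$ is convex and $K_\omega$ is a convex body. Near $e_n$ it has the form required in Lemma \ref{pole}, with
\[
\Psi(z)=1-\big(1-|z|^2-\omega(q_0(z))\big)^{1/2}=\big(\tfrac12+o(1)\big)\big(|z|^2+\omega(q_0(z))\big)\qquad(z\to0).
\]
Since $\omega(s)/s^2\to\infty$, condition \eqref{asymp} holds with $\omega/2$ in place of $\omega$. Apply the same three lemmas.
\end{proof}

\subsection{Conical points and generic bodies}
A function is \emph{sublinear} if it is convex and positively homogeneous of degree one.

\begin{lemma}\label{sublinear}
Let $h$ be a sublinear function on $\R^2$ that is not the maximum of finitely many linear forms. Then $h-\nu$ is wide for some linear form $\nu$.
\end{lemma}

\begin{proof}
Suppose that for every ray from the origin, $h$ were linear on a small sector on each side of that ray. By compactness of the circle, $h$ would then be piecewise linear, and hence a maximum of finitely many linear forms. So there are a ray, and a side of it, on which this fails.

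Wideness is unaffected by an invertible linear change of variables. We may therefore take the ray to be the positive $\zeta_1$-axis and the side to be $\zeta_2>0$. Choose $\nu$ so that $q=h-\nu$ and the convex function $g(s)=q(1,s)$ satisfy $g(0)=g'(0)=0$. Here $g'$ denotes the right derivative. Then $g(s)>0$ for all $s>0$, by the choice of the ray. Moreover $g'(s)\to0$ and $g(s)/s\to0$ as $s\downarrow0$.

Fix $t\in[1,2]$ and $R>1$, and consider the point
\[
\zeta(s)=\frac{t}{g(s)}\,(1,s).
\]
We have $q(\zeta(s))=t$, and both coordinates of $\zeta(s)$ tend to $+\infty$ as $s\downarrow0$. For small $s$, the disc of radius $R$ about $\zeta(s)$ therefore lies in the sector $\{0<\zeta_2<2s\zeta_1\}$. On that sector $q(\zeta)=\zeta_1g(\sigma)$ with $\sigma=\zeta_2/\zeta_1$. So almost everywhere on it,
\[
|\partial_2q|=g'(\sigma)\le g'(2s),\qquad|\partial_1q|=\sigma g'(\sigma)-g(\sigma)\le2s\,g'(2s).
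\]
Both bounds tend to $0$ with $s$. Hence $|q-t|<1/R$ on the disc when $s$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{more}(a)]
Let $\xi_0\in\partial K$ have a tangent cone that is not polyhedral. The directional derivative
\[
h(u)=\lim_{\delta\downarrow0}\frac{\rho(\xi_0+\delta u)-1}{\delta}
\]
is the support function of the subdifferential $\Gamma=\partial\rho(\xi_0)$. This is a compact convex subset of the hyperplane $\{v:v\cdot\xi_0=1\}$. In particular,
\begin{equation}\label{radial}
h(u+a\xi_0)=h(u)+a\qquad(a\in\R).
\end{equation}
The tangent cone is $\{h\le0\}$, so $\Gamma$ is not a polytope.

By a theorem of Klee \cite{Kl}, a compact convex set is a polytope if all of its two-dimensional projections are polytopes. (For $n=3$ this is not needed, since $\Gamma$ is planar.) So there is a linear map $\iota:\R^2\to\R^n$ such that $h\circ\iota$ is not a maximum of finitely many linear forms. By Lemma \ref{sublinear}, $q=h\circ\iota-\nu$ is wide for some linear form $\nu$.

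Define
\[
A_\delta\zeta=\xi_0+\delta\big(\iota\zeta-\nu(\zeta)\xi_0\big).
\]
By \eqref{radial}, $\rho(A_\delta\zeta)=1+\delta q(\zeta)+o(\delta)$ for each $\zeta$. Thus $K$ imitates $q$, and Lemmas \ref{blocks} and \ref{hump} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{more}(c)]
The convex bodies form an open subset of the complete metric space of nonempty compact convex sets, so they form a Baire space. Let $\mathcal U_j$ be the set of bodies that have a $j$-block. The value of the gauge at a fixed point depends continuously on the body. By (ii), a $j$-block for $K$ is therefore a $j$-block for all nearby bodies, and $\mathcal U_j$ is open.

To see that $\mathcal U_j$ is dense, fix a body $K$ and a closed half-space that contains $K$ and supports it at a point $\xi_0$. Approximate this half-space by circular cones $\mathcal C$ with aperture tending to $\pi$ and apex at an interior point of $K$ tending to $\xi_0$. Then $K\cap\mathcal C\to K$. The body $K\cap\mathcal C$ has a circular tangent cone at the apex, so it lies in $\mathcal U_j$ by the proof of (a).

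Hence $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ set, and Lemma \ref{hump} applies to each of its elements.
\end{proof}

\section{Some other variants}\label{variants}

We first return to Stein's question.

\begin{proof}[Proof of Corollary \ref{weights}]
Each of the bodies in question has a $j$-block $(Q,\mathcal R)$ for every $j$. Suppose the conclusion fails. Then there are a number $M$ and a set $X$ with $0<|X|<\infty$ on which $w\ge1/M$ and $W\le M$.

Let $f_N(x)=1_X(x)Q(Nx)$. By \eqref{twoweight},
\[
\int_X(S_K^*f_N)^2\le M^2|X|.
\]
Take $\xi\in\spec Q$ and $r\in\mathcal R$. By (ii), $\xi$ is not on the boundary of $rK$. So the indicator of $N(rK-\xi)$ tends pointwise to the constant $1_{rK}(\xi)$ as $N\to\infty$. By Plancherel's theorem and dominated convergence,
\[
\big\|S_{NrK}f_N-1_X\,(S_{rK}Q)(N\,\cdot)\big\|_2\longrightarrow0.
\]
For a continuous periodic function $g$ we have $\int_Xg(Nx)\,dx\to|X|\int_{\T^n}g$. Therefore
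\[
\liminf_{N\to\infty}\int_X(S_K^*f_N)^2\ge|X|\int_{\T^n}\max_{r\in\mathcal R}|S_{rK}Q|^2\ge\tfrac12\,16^j\,|X|.
\]
This is a contradiction for large $j$.
\end{proof}

By the Rademacher--Menshov theorem, the condition $\sum|\hat F(\xi)|^2\log^2(2+|\xi|)<\infty$ implies almost everywhere convergence of $S_{rK}F$ for every convex body $K$. For the double cone, some power of the logarithm is necessary.

\begin{theorem}\label{weyl}
Let $n\ge3$, let $K=\{|\xi'|+|\xi_n|\le1\}$, and let $0\le a<1/2$. There is a continuous function $F$ on $\T^n$ with
\[
\sum_{\xi\in\Z^n}|\hat F(\xi)|^2\log^a(2+|\xi|)<\infty
\]
such that $\limsup_{r\to\infty}|S_{rK}F|=\infty$ almost everywhere.
\end{theorem}

\begin{proof}
For $j\ge2$, let $P_j$ now denote the polynomial given by Lemma \ref{tree} with $q=q_0$, $m=2^j$ and $\eps=2^{-j/2}/j$. Let $N_j=2^{C_14^j}$, where the integer $C_1$ is so large that $|\zeta|<N_j$ on $\spec P_j$. Put
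\[
Q_j(x)=e(N_jx_n)\,P_j(x_1-x_n,x_2),\qquad F=\sum_{j\ge2}j^22^{-j/2}\,Q_j.
\]
The series converges uniformly. As in \eqref{cone}, the frequency of $Q_j$ corresponding to $\zeta$ has gauge $N_j+q_0(\zeta)\in(N_j+1,N_j+2)$. So the spectra of the $Q_j$ lie in disjoint shells, and
\[
\sum_\xi|\hat F(\xi)|^2\log^a(2+|\xi|)\lesssim\sum_jj^42^{-j}4^{aj}<\infty.
\]
By \eqref{big},
\[
\sup_{N_j\le r\le N_j+2}|S_{rK}F|\ge\frac j{16}-C
\]
outside a set of measure $C(j^{-2}+2^{-j})$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{remark}
Theorems \ref{poly} and \ref{more}(a) together settle Conjecture \ref{lusin} for pyramids. If $K\subset\R^n$, $n\geq3$, is the convex hull of a point and an $(n-1)$-dimensional compact convex set, then the conjecture holds for $K$ exactly when $K$ is a polytope.

Part (a) also applies to some familiar norms. One is $|\xi^{(1)}|+|\xi^{(2)}|$ on $\R^k\times\R^l$ with $k\geq2$ and $l\geq1$. Another is the operator norm on real $2\times2$ matrices, whose tangent cone at the identity is $\{Y:Y+Y^{\mathsf T}\le0\}$.
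\end{remark}

\begin{remark}
Each set $\mathcal U_j$ is open and dense, and the proof of Corollary \ref{weights} gives $\|S_K^*\|_{L^2\to L^2}\ge4^j/\sqrt2$ for $K\in\mathcal U_j$. So for $n\ge3$ this norm is unbounded over the smooth, positively curved bodies in any Hausdorff neighborhood of the ball. An $L^2$ bound for the spherical partial sums, if there is one, must use more than convexity and qualitative smoothness. Conjecture \ref{lusin} remains open for the ball.
\end{remark}

\end{document}
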